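# On Testing Tensor Rank with a Number of Copies Free of the Tensor Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the distance of an unknown quantum state from the superpositions of $r$ product states can be estimated to accuracy $\varepsilon$ from $\mathrm{poly}(r/\varepsilon)$ copies, whatever the number of modes and their dimensions. For deciding whether a pure state has tensor rank at most $r$ or is $\varepsilon$-far from all such states, $\mathrm{poly}(r)/\varepsilon^2$ copies suffice, and the dependence on $\varepsilon$ is optimal. For tensors of arbitrary order, bounds of this kind were known only for $r=1$. The argument compares the residual of a rank-$r$ fit to a tensor with the residual of a rank-$r$ fit to a reshaped version of it. We prove that merging the modes at random into $\mathrm{poly}(r/\delta)$ groups lowers the squared residual by at most a fraction $\delta$ in expectation. This holds for every tensor, with no assumption on the conditioning of its approximations.

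## 1 Introduction

Tensors with many modes arise as panels of time series, as joint distributions and as states of many-body quantum systems. Their simplest low-dimensional description is a short sum of product terms, and the least number of terms is the tensor rank. Whether this description fits should be checked before it is used. For a quantum state the cost of the check is the number of copies consumed (Montanaro and de Wolf, 2016), and ideally it does not grow with the system.

For tensors of arbitrary order, this ideal has been reached at rank one. Harrow and Montanaro (2013) test for product states with $O(1/\varepsilon^2)$ copies, and Beckey et al. (2026) determine the exact soundness of their test. Few other classes are known to behave in this way. Iyer et al. (2026) list product and stabiliser states, add Gaussian states, and ask which further classes can be tested with a constant number of copies. Product states have two standard enlargements. Matrix product states of bond dimension $r\ge2$ need $\Omega(\sqrt n)$ copies on $n$ modes (Soleimanifar and Wright, 2022; see also Lovitz and Lowe, 2024). For the other enlargement, tensor rank at most $r$, we know of no bound free of $n$, even for $r=2$. We settle this case.

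To see the approach, consider the model

$$\psi=\sum_{l=1}^r a_{l,1}\otimes a_{l,2}\otimes\cdots\otimes a_{l,n}+E. \tag{1.1}$$

If modes 1 and 2 are merged, (1.1) becomes a model of order $n-1$ whose first loading vectors are the Kronecker products $a_{l,1}\otimes a_{l,2}$. A rank-$r$ fit to the reshaped tensor ignores this Kronecker structure, so its residual can only be smaller. Cen and Lam (2025) test for Kronecker structure in Tucker factor models by comparing the residuals of a full fit and a reshaped fit. We borrow their comparison and use it in the opposite direction. When the merged modes are chosen at random, the two residuals nearly agree for every tensor. A problem of bounded order can then replace the original one.

The closest earlier result is that of Bao et al. (2026). For $r=1$ they show that colouring the modes with a bounded number of colours approximates the best product fidelity, and they derive a fully tolerant test. The passage to a bounded number of colours is their device. A new difficulty appears for $r\ge2$. A best approximation need not exist, and the terms of a nearly best one can be huge and cancel (de Silva and Lim, 2008). The terms therefore cannot be corrected one at a time.

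Our problem also differs from two others that involve bounded rank. Draisma and Kuttler (2014) prove that border rank at most $r$ is decided by contractions of bounded order. Their theorem concerns exact membership and gives no control of distances. For two modes, tensor rank is Schmidt rank, whose testing is well understood (O'Donnell and Wright, 2015; Chen et al., 2024; Wang, 2026). Matrix unfoldings alone cannot test the rank of higher order tensors; see Example 2.

The paper makes three contributions. The first is a reshape theorem with relative error, valid for all tensors. The second is an estimator of the best rank-$r$ fidelity of any state, pure or mixed, from $\mathrm{poly}(r/\varepsilon)$ copies. The third is a test showing that the copy complexity of tensor rank is $\Theta(1/\varepsilon^2)$ for each fixed $r$.

Section 2 fixes the notation. Section 3 states the reshape theorem and constructs the statistics. Section 4 gives their guarantees, and Section 5 has three examples. All proofs are in the Appendix.

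## 2 Notations and Tensor Reshape

### 2.1 Notations

We write $[n]=\{1,\dots,n\}$ for an integer $n$, and $[v]=vv^*$ for a vector $v$. Logarithms are natural. The letter $C$ and the constants in $O(\cdot)$ are absolute. The symbol $\circ$ is the Hadamard product, $J$ is the all-ones matrix, and $\preceq$ is the positive semi-definite order. We often use Schur's product theorem: if $A\preceq B$ and $G\succeq0$, then $A\circ G\preceq B\circ G$. For a Hermitian operator $N$, $\mathbb 1\{N\le k\}$ is the corresponding spectral projector.

**Tensor-related notations.** An order-$n$ tensor is a vector in $H_1\otimes\cdots\otimes H_n$, where the $H_i$ are finite-dimensional complex Hilbert spaces. Its rank is the least number of product vectors with that sum. A state is an operator $\rho\succeq0$ of trace one, and its mode-$i$ marginal is its partial trace over all other modes. For nonzero vectors, put

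$$\omega(a,b)=1-\frac{|\langle a,b\rangle|^2}{\|a\|^2\|b\|^2}.$$

Then $\sqrt\omega$ is the trace distance between the corresponding pure states, and it satisfies the triangle inequality.

### 2.2 Reshaping along a colouring

A colouring is a map $\kappa:[n]\to[q]$. Reshaping along $\kappa$ regards a tensor as one of order $q$, whose $j$-th mode is $\bigotimes_{i:\kappa(i)=j}H_i$. An unused colour gives a mode of dimension one. Reshaping is a linear isometry and does not increase rank. A random $q$-colouring gives the modes independent uniform colours.

## 3 Rank-$r$ Model and Testing its Fit

### 3.1 Residuals of the full and the reshaped fit

**Definition 1.** (Residual and fidelity) For a tensor $\psi$ and a state $\rho$, let

$$\mathrm{Res}_r(\psi)=\inf_{\operatorname{rank}T\le r}\|\psi-T\|^2,\qquad F_r(\rho)=\sup_{\operatorname{rank}\phi\le r,\ \|\phi\|=1}\langle\phi,\rho\phi\rangle .$$

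Write $\mathrm{Res}_r(\psi;\kappa)$ and $F_r(\rho;\kappa)$ for the same quantities after reshaping along $\kappa$.

For a unit vector, $\mathrm{Res}_r(\psi)=1-F_r([\psi])$ is the squared trace distance to the states of rank at most $r$. For every $\kappa$ we have $\mathrm{Res}_r(\psi;\kappa)\le\mathrm{Res}_r(\psi)$ and $F_r(\rho;\kappa)\ge F_r(\rho)$. The next theorem reverses both inequalities on average.

**Theorem 1.** (Random Reshape Theorem) *There is an absolute constant $C_0$ with the following property. Let $\kappa$ be a random $q$-colouring and $\delta=C_0r^5q^{-1/12}$. For every order $n$, all mode dimensions, every tensor $\psi$ and every state $\rho$,*

$$\mathbb E\,\mathrm{Res}_r(\psi;\kappa)\ge(1-\delta)\,\mathrm{Res}_r(\psi),\qquad \mathbb E\,F_r(\rho;\kappa)\le F_r(\rho)+\delta .$$

**Remark 1.** The first bound has relative error. The number of colours needed to retain half of the residual therefore does not depend on how small that residual is. This is what yields the optimal dependence on $\varepsilon$ in Theorem 3.

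### 3.2 A test on tensor rank

Given copies of an unknown unit vector $\psi$, we consider

$$\mathsf H_0:\ \mathrm{Res}_r(\psi)=0\qquad\text{against}\qquad \mathsf H_1:\ \mathrm{Res}_r(\psi)\ge\varepsilon^2. \tag{3.1}$$

The null contains all states of rank at most $r$ and their limits. We also consider estimating $F_r(\rho)$ for an arbitrary state $\rho$. This covers the fully tolerant problem of separating $F_r(\rho)\ge a$ from $F_r(\rho)\le a'$ for any $a>a'$.

### 3.3 Constructing the test statistics

After reshaping there are $q$ modes, but their dimensions are unbounded. We therefore build observables in a fixed dimension $s\ge r$ and transfer them to all dimensions.

Let $\mathcal F_s$ be the closure of the set of unit vectors of rank at most $r$ in $(\mathbb C^s)^{\otimes q}$. For a finite set $\mathcal N\subset\mathcal F_s$ and an integer $t$, put

$$M_{\mathcal N}=\mathbb E_U\sum_{\phi\in\mathcal N}[U\phi]^{\otimes t}, \tag{3.2}$$

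where $U=U_1\otimes\cdots\otimes U_q$ has independent Haar unitary factors. Lemma 8 writes $M_{\mathcal N}$ as a combination of operators that permute the $t$ copies of each mode. In that form it can be measured in any mode dimensions.

For estimation, let $\nu_t=(t+1)^{qrs}$. Choose $\mathcal N_t\subset\mathcal F_s$ so that $\{\phi^{\otimes t}:\phi\in\mathcal N_t\}$ is a basis of $\operatorname{span}\{\phi^{\otimes t}:\phi\in\mathcal F_s\}$, of maximal volume among such bases. Set $M_t=\nu_tM_{\mathcal N_t}$. On $m\ge t$ copies, define

$$Y=\binom mt^{-1}\sum_{S\subset[m],\,|S|=t}(M_t\text{ acting on the copies in }S). \tag{3.3}$$

For testing, take $s=r$ and let $\mathcal N_*$ be a maximal subset of $\mathcal F_r$ whose points are at trace distance at least $\eta=(1000t)^{-1/2}$ from each other.

## 4 Assumptions and Theoretical Results

### 4.1 Assumptions

Nothing is assumed about the unknown state beyond (A1). Conditions (R1) and (R2) only fix tuning parameters.

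- **(A1)** We receive independent copies of the state and may measure them jointly. The integer $r$ and the accuracy $\varepsilon\in(0,1)$ are given.
- **(R1)** (Estimation) Let $q=\lceil(20C_0r^5/\varepsilon)^{12}\rceil$, $\beta=\varepsilon/12$ and $s=\lceil2rq^2/\beta^2\rceil$. With $B_t=\nu_t^4e^{qrs}$, let $t$ be the least positive integer with $\beta t\ge\log(400B_t)$, and let $m=\lceil t/\beta\rceil$.
- **(R2)** (Testing) Let $q=\lceil(40C_0r^5)^{12}\rceil$, $g=qr^2$, $t=\lceil C_2\,g\log(2g)/\varepsilon^2\rceil$ and $\tau=1/(100qt)$, where $C_2$ is a large absolute constant.

We use the rank test of O'Donnell and Wright (2015) in the following form. With $O(r^2/\tau)$ copies of a state $\sigma$ of any dimension, it always accepts if $\sigma$ has rank at most $r$. It rejects with probability at least $2/3$ if the eigenvalues of $\sigma$ beyond the $r$ largest sum to at least $\tau$.

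### 4.2 Main results and test design

**Theorem 2.** *Under (A1) and (R1), reshape along a random $q$-colouring, measure $Y$ on $\rho^{\otimes m}$, and let $\widehat F$ be the $t$-th root of the outcome. For every state $\rho$,*

$$\mathbb P\big(|\widehat F-F_r(\rho)|\le\varepsilon\big)\ge4/5 .$$

*The number of copies is $m=O\big(r^{182}\varepsilon^{-40}\log(2r/\varepsilon)\big)$, for all $n$ and all mode dimensions.*

For (3.1) we use the following procedure, tuned by (R2).

**Testing algorithm**

1. Reshape along a random $q$-colouring.
2. For each of the $q$ marginals, run the rank test three times on fresh copies. Reject if any run rejects.
3. Measure $M_{\mathcal N_*}$ on $t$ fresh copies. Accept if and only if the outcome is at least $1/100$.

**Theorem 3.** *Under (A1) and (R2), the algorithm errs with probability at most $1/10$ under each hypothesis in (3.1). It uses $O\big(r^{184}\log(2r)/\varepsilon^2\big)$ copies, for all $n$ and all mode dimensions.*

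**Remark 2.** (Optimality) Chen et al. (2024) prove that testing Schmidt rank at most $r$ against $\varepsilon$-far states needs $\Omega(r/\varepsilon^2)$ copies, for small $\varepsilon$ and unrestricted dimensions. Appending fixed product modes does not change $\mathrm{Res}_r$, so the bound holds for every $n\ge2$. Hence (3.1) has copy complexity $\Theta(1/\varepsilon^2)$ for fixed $r$, and a polynomial dependence on $r$ is necessary.

**Remark 3.** We have not optimised the exponents of $r$, nor the exponent of $\varepsilon$ in Theorem 2. The test has two-sided error, and we make no claim about running time. At $r=1$ we do not claim to improve the bounds cited in Section 1.

## 5 Examples

**Example 1.** (The number of colours must grow) Let $r=1$ and $\psi=(e_0\otimes e_0+e_1\otimes e_1)/\sqrt2$. Then $\mathrm{Res}_1(\psi)=1/2$. The two modes share a colour with probability $1/q$, so $\mathbb E\,\mathrm{Res}_1(\psi;\kappa)=(1-1/q)/2$. Thus $\delta$ in Theorem 1 cannot decay faster than $1/q$.

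**Example 2.** (Unfoldings do not suffice) For $r\ge4$, the tensors of rank at most $r$ in $(\mathbb C^r)^{\otimes3}$ depend on $3r^2<r^3$ parameters. A generic $\psi$ therefore has $\mathrm{Res}_r(\psi)>0$. Yet $\mathrm{Res}_r(\psi;\kappa)=0$ for every $2$-colouring.

**Example 3.** (Cancellation) The W state is proportional to $\lim_{x\to0}x^{-1}\{(e_0+xe_1)^{\otimes n}-e_0^{\otimes n}\}$. It satisfies $\mathsf H_0$ with $r=2$, although the two terms diverge. For this reason all estimates below are uniform over the span of the terms and never involve their coefficients.

## Appendix: Proof of theorems and lemmas

**A high-level summary of proofs.** For Theorem 1 it is enough to merge the modes in random pairs and then iterate. The steps are as follows.

1. The terms of a reshaped fit fall into clusters whose spans are almost orthogonal (Lemmas 1 and 2).
2. Each cluster that matters lies near a product vector from a short list, fixed before the pairs are drawn (Lemmas 3 and 4).
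3. Near such a vector, the Kronecker structure can be restored in all terms at once (Lemmas 5 and 6). Lemma 7 combines these three steps.
4. Lemmas 8 to 10 handle the testing problem of bounded order.

Several familiar devices are adapted here. Bases of maximal volume go back to Auerbach. The peeling in Lemma 5 follows the spanner bundles of Koutis (2014), and the list in Lemma 7 is in the spirit of Frieze and Kannan (1999). Dominating tensor powers by one invariant operator is as in Hayashi (2009) and Christandl et al. (2009). Lemma 10 uses the rank method described by Alon (2009).

### A.1 Lemmas and proofs

In Lemmas 1 to 3 the tensor factors are called sites. For nonzero product vectors $R=\bigotimes_eR_e$ and $R'=\bigotimes_eR'_e$, put

$$d(R,R')=\sum_e\omega(R_e,R'_e).$$

The function $\sqrt d$ satisfies the triangle inequality. A *local projector* is a tensor product of orthogonal projectors, one for each site.

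**Lemma 1.** *Let $R_1,\dots,R_p$ be unit product vectors and let $S_1,\dots,S_p$ be disjoint sets of sites. Every $u\in\operatorname{span}(R_l)$ is an orthogonal sum $u_1+\dots+u_p$ in which $u_l$ has the tensor factor $\bigotimes_{e\in S_l}R_{l,e}$. In particular, $\sum_l\|u_l\|\le\sqrt p\,\|u\|$.*

***Proof of Lemma 1.*** Let $\Pi_l=\prod_{e\in S_l}[R_{l,e}]$. These projectors commute, and $\prod_l(I-\Pi_l)$ annihilates every $R_l$, hence also $u$. Take $u_l=\Pi_l\prod_{l'<l}(I-\Pi_{l'})u$. $\square$

**Lemma 2.** (Separation) *Consider two families of at most $p$ unit product vectors each, with $d(R,R')\ge\theta$ for all $R$ in the first and $R'$ in the second. For $u,v$ in their respective spans and any local projectors $P,P'$,*

$$|\langle Pu,P'v\rangle|\le p\,e^{-(\theta/p^2-1)/6}\,\|u\|\,\|v\|.$$

***Proof of Lemma 2.*** Consider one site, with unit vectors $a,a'$ and projectors $P_e,P'_e$. If $b=P_ea$ and $b'=P'_ea'$ are nonzero, the triangle inequality for $\sqrt\omega$ gives

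$$|\langle b,b'\rangle|^2=\{1-\omega(a,b)\}\{1-\omega(b,b')\}\{1-\omega(b',a')\}\le e^{-\omega(a,a')/3}. \tag{A.1}$$

The outer inequality also holds if $b$ or $b'$ vanishes.

There are $n_0\le p^2$ pairs $(R_l,R'_{l'})$. Let them take turns, each choosing a remaining site at which its own value $\omega(R_{l,e},R'_{l',e})$ is largest. The $j$-th choice of a pair is worth at least its $(jn_0)$-th largest value, and all values lie in $[0,1]$. The resulting disjoint sets $S_{ll'}$ therefore satisfy

$$\sum_{e\in S_{ll'}}\omega(R_{l,e},R'_{l',e})\ge\theta/p^2-1.$$

Apply Lemma 1 to $u$ with the sets $\bigcup_{l'}S_{ll'}$, and to $v$ with the sets $\bigcup_lS_{ll'}$. Both $u_l$ and $v_{l'}$ have known product factors on $S_{ll'}$. By (A.1),

$$|\langle Pu_l,P'v_{l'}\rangle|\le e^{-(\theta/p^2-1)/6}\|u_l\|\|v_{l'}\|.$$

Summing over $l$ and $l'$ completes the proof. $\square$

**Lemma 3.** (Concentration) *Let $a$ be a unit product vector, $N_e=I-[a_e]$ and $N=\sum_eN_e$. Let $V$ be spanned by at most $p$ product vectors $R_l$ with $d(R_l,a)\le D$. For $u\in V$ and $k\ge0$,*

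$$\|\mathbb 1\{N\ge k\}u\|^2\le2p\,e^{D-k/(8p)}\|u\|^2. \tag{A.2}$$

*Moreover, the numbers $\lambda_e=\max\{\|N_eu\|^2:u\in V,\|u\|=1\}$ satisfy*

$$\sum_e\lambda_e\le8p^2\{D+\log(2p)+1\}. \tag{A.3}$$

***Proof of Lemma 3.*** Normalise the $R_l$, and repeat some of them so that there are exactly $p$. The bound (A.2) is trivial unless $k>8p\log(2p)$. Assign the sites independently and uniformly to sets $S_1,\dots,S_p$, and put

$$N^{(l)}=\sum_{e\in S_l}N_e,\qquad Q=\prod_l\mathbb 1\{N^{(l)}\ge k/(2p)\}.$$

Fix a set of at least $k$ sites. By Chernoff's bound, some $S_l$ receives fewer than $k/(2p)$ of them with probability at most $pe^{-k/(8p)}\le1/2$. The $N_e$ commute, so $\mathbb EQ\succeq\frac12\mathbb 1\{N\ge k\}$.

For a fixed assignment, decompose $u$ by Lemma 1. In the vector $u_l$, the count $N^{(l)}$ is a sum of independent Bernoulli variables whose means total at most $D$. Markov's inequality for $2^{N^{(l)}}$ gives

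$$\|Qu_l\|^2\le2^{-k/(2p)}e^D\|u_l\|^2.$$

Thus $\|Qu\|^2\le p\,e^{D-k/(8p)}\|u\|^2$, and averaging proves (A.2).

Integrating (A.2) over $k$ gives $\langle u,Nu\rangle\le8p\{D+\log(2p)+1\}\|u\|^2$. Each $\lambda_e$ is at most the trace of the compression of $N_e$ to $V$. Since $\dim V\le p$, this proves (A.3). $\square$

In Lemmas 4, 6 and 7 there are $2q$ modes, and $\mu$ denotes a perfect matching of them. A vector is *$\mu$-product* if it is a product over the edges of $\mu$, and $d_\mu$ is the function $d$ with these edges as sites. "Fully product" and the plain symbol $d$ refer to single modes. For fully product vectors, $d\le2d_\mu$.

For a unit $\mu$-product vector $a$, let $N_a=\sum_{e\in\mu}(I-[a_e])$. Let $\pi(a)=\bigotimes_i\pi_i$, where $\pi_i$ is a top unit eigenvector of the mode-$i$ marginal of $[a]$.

**Lemma 4.** *Let $a$ be a unit $\mu$-product vector and $a'$ a unit $\mu'$-product vector. Let $u,u'$ have norm at most one and lie in the ranges of $\mathbb 1\{N_a\le k\}$ and $\mathbb 1\{N_{a'}\le k\}$ respectively. If $|\langle u,u'\rangle|\ge1/q$, then*

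$$d_\mu(a,\pi(a'))\le|\mu\cap\mu'|+48(k\log4+\log q).$$

***Proof of Lemma 4.*** Write $\pi=\pi(a')$, and $\omega_e=\omega(a_e,\pi_i\otimes\pi_j)$ for $e=\{i,j\}\in\mu$. If $e\notin\mu'$, let $f,f'$ be the two edges of $\mu'$ meeting $e$, and call $f\cup f'$ the window of $e$. On this window put $P_e=[a_e]\otimes I$ and $P'_e=[a'_f\otimes a'_{f'}]$.

Let $\sigma_i,\sigma_j$ be the marginals of $[a']$. The operator $\sigma_i\otimes\sigma_j$ has top eigenvector $\pi_i\otimes\pi_j$, and its other eigenvalues are at most $1/2$. Hence

$$\|P_eP'_e\|^2=\langle a_e,(\sigma_i\otimes\sigma_j)a_e\rangle\le1-\omega_e/2 .$$

It follows that $\frac14\|(I+P_e)(I+P'_e)\|\le\frac14(3+\|P_eP'_e\|)\le e^{-\omega_e/16}$.

Each window meets at most two others. Some set $W\subset\mu\setminus\mu'$ with pairwise disjoint windows therefore carries at least a third of $\sum_{e\in\mu\setminus\mu'}\omega_e$. Put

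$$L=\sum_{e\in W}(I-P_e),\qquad L'=\sum_{e\in W}(I-P'_e).$$

The operator $L$ commutes with $N_a$ and satisfies $L\preceq N_a$, and likewise for $L'$ and $N_{a'}$. So $\|2^Lu\|$ and $\|2^{L'}u'\|$ are at most $2^k$. Since $2^{-L}=\prod_{e\in W}(I+P_e)/2$, we obtain

$$q^{-1}\le|\langle u,u'\rangle|\le4^k\|2^{-L}2^{-L'}\|\le4^k\exp\Big(-\sum_{e\in W}\omega_e/16\Big).$$

Take logarithms, and note that each common edge contributes at most one to $d_\mu$. $\square$

**Lemma 5.** *Let $(K_i)_{i\in\mathcal I}$ be finitely many positive semi-definite matrices of a common size at most $p$, and let $h\ge1$ be an integer. After removing at most $ph$ indices, every remaining index $i$ satisfies*

$$K_i\preceq\frac{2p^2}{h}\sum_{j\in\mathcal I\setminus Z}K_j\qquad\text{for all sets }Z\text{ with }|Z|\le h/2. \tag{A.4}$$

***Proof of Lemma 5.*** Write each $K_i$ as a sum of at most $p$ terms $[v]$. Among all these vectors $v$, choose a basis of their span with maximal volume. By Cramer's rule, each $v$ has coefficients of modulus at most one in this basis.

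Let $S_1$ be the set of at most $p$ indices supplying the basis. Cauchy–Schwarz gives $[v]\preceq p\sum_{j\in S_1}K_j$, and so $K_i\preceq p^2\sum_{j\in S_1}K_j$ for all $i$. Remove $S_1$ and repeat, obtaining disjoint sets $S_1,\dots,S_h$. At least $h/2$ of them avoid $Z$, and averaging over those gives (A.4). $\square$

Fix a fully product unit vector $\pi$, and let $n_i=I-[\pi_i]$. A vector $v\in H_i$ with $\langle\pi_i,v\rangle\ne0$ has *slope* $v/\langle\pi_i,v\rangle-\pi_i$, which is orthogonal to $\pi_i$.

Consider a family of at most $p$ fully product vectors. Let $\mathcal I$ be the set of modes at which all its factors have slopes, and let $K_i$ be the Gram matrix of those slopes. Call a set $\mathcal H$ of modes *admissible* if every $i\notin\mathcal H$ lies in $\mathcal I$ and satisfies (A.4). Admissibility is preserved when $\mathcal H$ is enlarged or the family is reduced. If all members are within $d$-distance $2D$ of $\pi$, at most $2pD$ modes lie outside $\mathcal I$. Lemma 5 then gives an admissible set of size at most $2pD+ph$.

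**Lemma 6.** (Restoring the Kronecker structure) *For $D\ge0$ and $\zeta\in(0,1)$, put*

$$\Gamma=8p^2\{2D+\log(2p)+1\},\qquad b=\lceil64\Gamma^2/\zeta^2\rceil,\qquad h=\lceil128p^2\Gamma b/\zeta^2\rceil. \tag{A.5}$$

*Let $(R_l)_{l\in A}$ be at most $p$ unit $\mu$-product vectors with $d_\mu(R_l,\pi)\le D$. Suppose that those with $l\in A_0\subset A$ are fully product, and that $\mathcal H$ is admissible for them and contains no edge of $\mu$.*

*Then there are a set $X\subset\mu$ with $|X|\le b$, an endpoint $i(e)\notin\mathcal H$ of each $e\in X$, and fully product vectors $\widetilde R_l$, possibly zero, with the following properties. We have $\widetilde R_l=R_l$ for $l\in A_0$, and for all coefficients $c_l$,*

$$\Big\|\sum_lc_l\widetilde R_l-P\sum_lc_lR_l\Big\|\le\zeta\Big\|\sum_lc_lR_l\Big\|,\qquad P=\prod_{\{i,j\}\in\mu\setminus X}(I-n_in_j)\prod_{e\in X}(I-n_{i(e)}).$$

***Proof of Lemma 6.*** *Step 0: a Gram matrix inequality.* Consider at most $p$ nonzero product vectors over some set of edges of $\mu$, each within distance $2D$ of $\pi$ on those edges. Define $\lambda_e$ as in Lemma 3 with $a=\pi$, so that $\sum_e\lambda_e\le\Gamma$. Let $G_e$ be the Gram matrix of the factors at $e$. Let $G$ be the Hadamard product of all $G_e$, and $G_{-e}$ the product with $e$ omitted.

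Suppose $\lambda_e\le1/2$, where $e=\{i,j\}$. Every factor at $e$ then has $\omega\le1/2$ relative to $\pi_i\otimes\pi_j$. The $l$-th factor can be written as

$$\alpha_l(\pi_i\otimes\pi_j+x_l\otimes\pi_j+\pi_i\otimes y_l+z_l), \tag{A.6}$$

with $\alpha_l\ne0$, $x_l\perp\pi_i$, $y_l\perp\pi_j$ and $z_l$ in the range of $n_in_j$. Let $K^x,K^y,K^z$ be the Gram matrices of the $x_l$, $y_l$ and $z_l$. Let $K^e$ be their sum, and put $W=(\bar\alpha_l\alpha_{l'})_{l,l'}$.

Then $G_e=W\circ(J+K^e)$, and the definition of $\lambda_e$ says that

$$W\circ K^e\circ G_{-e}\preceq\lambda_e\,W\circ(J+K^e)\circ G_{-e}.$$

Hadamard multiplication by $W$ is congruence by an invertible diagonal matrix. Cancelling it and using $\lambda_e\le1/2$, we get

$$K^e\circ G_{-e}\preceq2\lambda_eG_{-e}. \tag{A.7}$$

*Step 1: all but $b$ edges.* We treat the edges one at a time. While $b'>b$ edges remain untreated, choose one of them with $\lambda_e\le\Gamma/b'\le1/2$, computed for the current family. In every term, replace $z_l$ in (A.6) by $x_l\otimes y_l$.

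The new factor is $\alpha_l(\pi_i+x_l)\otimes(\pi_j+y_l)$. Factors that were already products do not change. If $\omega\le1/2$ is the old distance of a factor from $\pi_i\otimes\pi_j$, the new distance is at most

$$\|x_l\|^2+\|y_l\|^2\le\frac{\omega}{1-\omega}\le2\omega .$$

Each edge is treated at most once, so all terms stay within distance $2D$ of $\pi$ and Step 0 continues to apply.

Fix the coefficients $c=(c_l)$, and let $u$ be the initial combination and $v$ the current one. Treating $e$ changes $v$ into $(I-n_in_j)v+f$, where $f$ lies in the range of $n_in_j$. Using (A.7) twice, and then $W\preceq G_e$, we find

$$\|f\|^2=c^*(W\circ K^x\circ K^y\circ G_{-e})c\le4\lambda_e^2\,c^*(W\circ G_{-e})c\le4\lambda_e^2\|v\|^2 .$$

Thus $\|v\|^2$ grows by a factor of at most $1+4\lambda_e^2$. Let $P'$ be the product of the projectors $I-n_in_j$ over the edges treated so far. By orthogonality, each treatment raises $\|v-P'u\|^2$ by at most $\|f\|^2$.

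The numbers $4\lambda_e^2$ sum to at most $4\Gamma^2\sum_{b'>b}b'^{-2}\le\zeta^2/16$. At the end of this step, the combination $u^{(1)}$ therefore satisfies

$$\|u^{(1)}\|\le2\|u\|,\qquad\|u^{(1)}-P'u\|\le(\zeta/2)\|u\|. \tag{A.8}$$

Let $X$ be the set of untreated edges.

*Step 2: the edges in $X$.* Apply Step 0 to the current family restricted to $\mu\setminus X$, and let $G$ now denote its Gram matrix. Let $\mathcal G$ be the set of modes covered by the edges of $\mu\setminus X$ with $\lambda_e\le1/2$. The set $Z$ of all other modes has size at most $2b+4\Gamma\le h/2$.

Let $w_l$ be the direct sum of the slopes of the $l$-th term over the modes in $\mathcal G$, and let $K^w$ be the Gram matrix of the $w_l$. Multiply (A.7) by $G_e$, use $K^x+K^y\preceq K^e$, and sum over the edges covering $\mathcal G$. This gives

$$K^w\circ G\preceq2\Gamma G. \tag{A.9}$$

For each $e\in X$ choose an endpoint $i=i(e)\notin\mathcal H$. By (A.4), the Gram matrix of the mode-$i$ slopes of the terms in $A_0$ is at most $2p^2/h$ times the $A_0$ block of $K^w$. Hence there is a linear map $\Phi_e$ into $\pi_i^\perp$, with $\|\Phi_e\|^2\le2p^2/h$, that sends $w_l$ to the mode-$i$ slope of $R_l$ for every $l\in A_0$.

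For every $l\in A$, let $o_{l,e}$ be the vector on the other endpoint of $e$ obtained by contracting $R_{l,e}$ with $\pi_i$. Replace $R_{l,e}$ by

$$o_{l,e}\otimes(\pi_i+\Phi_ew_l).$$

Doing this for all $e\in X$ defines the fully product vectors $\widetilde R_l$. The terms in $A_0$ are unchanged.

The Gram matrix of the $o_{l,e}$ is at most that of the $R_{l,e}$. By (A.9), the Gram matrix $\widehat K_e$ of the $\Phi_ew_l$ satisfies $\widehat K_e\circ G\preceq\gamma G$, where $\gamma=4p^2\Gamma/h$.

Expand $\sum_lc_l\widetilde R_l$ according to the set $X'\subset X$ of edges on which $\Phi_ew_l$ is chosen rather than $\pi_i$. The pieces are mutually orthogonal. The piece with $X'=\emptyset$ is $P''u^{(1)}$, where $P''=\prod_{e\in X}(I-n_{i(e)})$. By Schur's theorem, the piece indexed by $X'$ has squared norm at most $\gamma^{|X'|}\|u^{(1)}\|^2$. Since $b\gamma\le\zeta^2/32$,

$$\Big\|\sum_lc_l\widetilde R_l-P''u^{(1)}\Big\|^2\le\{(1+\gamma)^b-1\}\|u^{(1)}\|^2\le\frac{\zeta^2}{4}\|u\|^2 .$$

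Combining this with (A.8) and $P=P''P'$ proves the lemma. $\square$

**Lemma 7.** (Merging in pairs) *There is an absolute constant $C_1$ such that the following holds whenever $\delta_q:=C_1r^5q^{-1/12}<1$. Let $\rho$ be a state on $2q$ modes and let $T_0$ have rank at most $r$. With probability at least $1-\delta_q$, a uniform perfect matching $\mu$ has this property: for every sum $T$ of at most $r$ $\mu$-product vectors, there is $\widetilde T$ of rank at most $r$ with*

$$\|\widetilde T-T_0\|\le(1+\delta_q)\|T-T_0\|,\qquad\|\rho^{1/2}(\widetilde T-T)\|\le\delta_q\|T-T_0\|. \tag{A.10}$$

***Proof of Lemma 7.*** Put $p=2r$, $\ell=\log q$ and $\zeta=p^{9/2}q^{-1/12}$. For large $C_1$ we have $q\ge p^2$ and $6/q\le\zeta^2<1$. Define

$$\theta=p^2(1+12\ell),\qquad D_1=p^2\theta,\qquad k_1=8p\{D_1+\log(2p)+2\ell\},$$

$$D_2=4\ell+48(k_1\log4+\ell),\qquad D=2D_1+2D_2,\qquad k=8p\{D+\log(2p)+2\ell\}.$$

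Take $\Gamma,b,h$ from (A.5). Then

$$D=O(p^5\ell),\quad k=O(p^6\ell),\quad\Gamma=O(p^7\ell),\quad b=O(p^{14}\ell^2\zeta^{-2}),\quad h=O(p^{23}\ell^3\zeta^{-4}).$$

Fix an expression of $T_0$ as a combination of at most $r$ fully product unit vectors, which we call its terms.

*Step 1: a list that does not depend on $\mu$.* Call a triple $(\mu',a,u)$ *relevant* if:

- $a$ is a unit $\mu'$-product vector for a matching $\mu'$;
- $u$ is a unit vector in the span of at most $p$ $\mu'$-product vectors, each within $d_{\mu'}$-distance $D_1$ of $a$;
- $\langle u,\rho u\rangle\ge\zeta^2$.

Suppose that $L$ relevant triples $(\mu_j,a_j,u_j)$ satisfy $|\langle u_j,u_{j'}\rangle|\le\zeta^2/2$ for $j\ne j'$. Then

$$L\zeta^2\le\Big\|\sum_j[u_j]\Big\|\le1+L\zeta^2/2,$$

so $L\le2/\zeta^2$. Fix a maximal such family. Every relevant triple then has $|\langle u,u_j\rangle|>\zeta^2/2$ for some $j$. The *anchors* are the vectors $\pi(a_j)$ together with the terms of $T_0$. There are $O(p\zeta^{-2})$ of them.

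For an anchor $\pi$, define $n_i$ as before, and put

$$Q_\pi=\mathbb 1\Big\{\sum_in_i\le2k\Big\},\qquad\rho_\pi=Q_\pi\rho Q_\pi .$$

Then $\sum_i\operatorname{tr}(n_i\rho_\pi)\le2k$. Take an admissible set of size at most $2pD+ph$ for the terms of $T_0$ within $d$-distance $2D$ of $\pi$. Add to it all modes with $\operatorname{tr}(n_i\rho_\pi)>\zeta^2/b$, and call the result $\mathcal H_\pi$. We have

$$|\mathcal H_\pi|\le2pD+ph+2kb/\zeta^2=O(p^{24}\ell^3\zeta^{-4}).$$

*Step 2: good matchings.* Call $\mu$ good if, for all $j$ and all anchors $\pi$:

- (i) $|\mu\cap\mu_j|\le4\ell$;
- (ii) $\mathcal H_\pi$ contains no edge of $\mu$;
- (iii) $\sum_{\{i,i'\}\in\mu}\operatorname{tr}(n_in_{i'}\rho_\pi)\le\zeta^2$.

A uniform matching shares at least $x$ edges with a fixed one with probability at most $\binom qx/\prod_{i=0}^{x-1}(2q-1-2i)\le1/x!$. So (i) fails for a given $j$ with probability at most $2/q$.

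A given pair is an edge with probability $1/(2q-1)$. So (ii) fails for a given anchor with probability at most $|\mathcal H_\pi|^2/q$. The sum in (iii) has mean at most $2k^2/q$, so (iii) fails with probability at most $2k^2/(q\zeta^2)$.

The total probability that $\mu$ is not good is

$$O(p^{49}\ell^6\zeta^{-10}/q)=O(p^4\ell^6q^{-1/6})\le\delta_q .$$

*Step 3: clusters.* Fix a good $\mu$ and a tensor $T$ as in the statement. Write $\Delta=T-T_0=\sum_lc_lR_l$, listing separately the at most $p$ unit terms of $T$ and of $T_0$. Join $l$ and $l'$ if $d_\mu(R_l,R_{l'})<\theta$, and call the connected components clusters. Each cluster $A$ has $d_\mu$-diameter at most $D_1$.

Put $\Delta_A=\sum_{l\in A}c_lR_l$ and $S^2=\sum_A\|\Delta_A\|^2$. For any projectors $P_A$ that are local over the edges of $\mu$, Lemma 2 gives

$$\Big|\,\Big\|\sum_AP_A\Delta_A\Big\|^2-\sum_A\|P_A\Delta_A\|^2\Big|\le\frac p{q^2}\Big(\sum_A\|\Delta_A\|\Big)^2\le\frac{S^2}q. \tag{A.11}$$

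Taking $P_A=I$ shows that $S^2\le\|\Delta\|^2/(1-1/q)$.

Keep a cluster if it contains a term of $T_0$, or if $\|\rho^{1/2}\Delta_A\|>\zeta\|\Delta_A\|$. We claim that all terms of a kept cluster lie within $d_\mu$-distance $D$ of one anchor. In the first case, the term of $T_0$ is such an anchor.

In the second case, let $a$ be any term of the cluster and $u=\Delta_A/\|\Delta_A\|$. The triple $(\mu,a,u)$ is relevant, so $|\langle u,u_j\rangle|>\zeta^2/2$ for some $j$. Apply $\mathbb 1\{N_a\le k_1\}$ to $u$ and $\mathbb 1\{N_{a_j}\le k_1\}$ to $u_j$. By (A.2) each vector moves by at most $1/q$, so their inner product keeps modulus at least $\zeta^2/2-2/q\ge1/q$. Lemma 4 and (i) give $d_\mu(a,\pi(a_j))\le D_2$. The triangle inequality for $\sqrt{d_\mu}$ proves the claim.

*Step 4: the new tensor.* For a kept cluster with anchor $\pi$, apply Lemma 6 with $\mathcal H=\mathcal H_\pi$ and with $A_0$ the terms of $T_0$ in the cluster. Those terms are within $d$-distance $2D$ of $\pi$, so $\mathcal H_\pi$ is admissible for them, and (ii) gives the remaining hypothesis. We obtain a projector $P_A$ and a vector $\widetilde\Delta_A=\sum_{l\in A}c_l\widetilde R_l$ with

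$$\|\widetilde\Delta_A-P_A\Delta_A\|\le\zeta\|\Delta_A\|. \tag{A.12}$$

For every other cluster, put $P_A=0$ and $\widetilde\Delta_A=0$.

Let $\widetilde T=T_0+\sum_A\widetilde\Delta_A$. All terms of $T_0$ are kept and unchanged, so they cancel. Hence $\widetilde T$ has rank at most $r$. By (A.11) and (A.12),

$$\|\widetilde T-T_0\|\le\{(1+1/q)^{1/2}+\zeta\sqrt p\}\,S .$$

For a kept cluster, $P_A$ commutes with $Q_\pi$. Condition (iii) and the choice $i(e)\notin\mathcal H_\pi$ give

$$\operatorname{tr}\{(I-P_A)\rho_\pi\}\le\zeta^2+b\cdot\zeta^2/b=2\zeta^2 .$$

A set of more than $2k$ modes meets more than $k$ edges, so (A.2) gives $\|(I-Q_\pi)\Delta_A\|\le\|\Delta_A\|/q$. Therefore

$$\|\rho^{1/2}(I-P_A)\Delta_A\|\le(\sqrt2\,\zeta+1/q)\|\Delta_A\| .$$

Together with (A.12), this yields $\|\rho^{1/2}(\widetilde\Delta_A-\Delta_A)\|\le4\zeta\|\Delta_A\|$. The same bound holds by definition for clusters that are not kept. Summing gives $\|\rho^{1/2}(\widetilde T-T)\|\le4\zeta\sqrt p\,S$. Since $\zeta\sqrt p=p^5q^{-1/12}$, both bounds in (A.10) hold for large $C_1$. $\square$

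In the remaining lemmas there are $q$ modes. Let $\mathcal A_t$ be the group algebra of $(S_t)^q$. It acts on $t$ copies of a tensor, with the $j$-th factor permuting the copies of mode $j$. An element is *positive* if it is positive semi-definite in every unitary representation.

We use three standard facts about Schur functions $s_\lambda$ and Schur–Weyl duality (see Macdonald, 1995).

- The commutant of the operators $U^{\otimes t}$ on $(\mathbb C^s)^{\otimes t}$ is spanned by the permutations. The irreducible representations of $S_t$ that occur are exactly those whose partition $\lambda$ has at most $s$ rows.
- If $\Pi_\lambda$ is the isotypic projector and $f^\lambda$ the dimension of the irreducible, then $\operatorname{tr}(\Pi_\lambda\sigma^{\otimes t})=f^\lambda s_\lambda(\sigma)$, evaluated at the eigenvalues of $\sigma$.
- Cauchy's identity states that $\sum_\lambda s_\lambda(x)s_\lambda(y)=\prod_{i,j}(1-x_iy_j)^{-1}$.

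**Lemma 8.** *The operator (3.2) is the action of a positive element of $\mathcal A_t$, again denoted by $M_{\mathcal N}$, with the following properties.*

*(a) In any mode dimensions, let $V_j\subset H_j$ have dimension at most $s$. Then $(\bigotimes_jV_j)^{\otimes t}$ is invariant under $M_{\mathcal N}$. On it, $M_{\mathcal N}$ acts as (3.2) does after each $V_j$ is embedded isometrically in $\mathbb C^s$.*

*(b) If $X\in\mathcal A_t$ is positive and $X\succeq[\phi]^{\otimes t}$ for all $\phi\in\mathcal F_s$, then $|\mathcal N|X-M_{\mathcal N}$ is positive.*

***Proof of Lemma 8.*** The operator (3.2) commutes with every $U^{\otimes t}$, so it comes from $\mathcal A_t$. Choose the element that vanishes on each irreducible representation involving a partition with more than $s$ rows. All other irreducibles occur in dimension $s$, so this element is positive.

Part (a) holds because permutations of copies commute with the embeddings. For (b), note that $\mathcal F_s$ is invariant under $U$, so $M_{\mathcal N}\preceq|\mathcal N|X$ in dimension $s$. This proves the inequality on the irreducibles occurring there, and $M_{\mathcal N}$ vanishes on the rest. $\square$

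**Lemma 9.** *The span of $\{\phi^{\otimes t}:\phi\in\mathcal F_s\}$ has dimension at most $\nu_t$. In any mode dimensions, $M_t\succeq[\phi]^{\otimes t}$ for every unit $\phi$ of rank at most $r$, and for limits of such vectors. For every state $\rho$ of order $q$,*

$$\operatorname{tr}(M_t\rho^{\otimes t})\le B_t\Big\{\sqrt{F_r(\rho)}+q\sqrt{2r/s}\Big\}^{2t},\qquad B_t=\nu_t^4e^{qrs}. \tag{A.13}$$

***Proof of Lemma 9.*** A tensor of rank at most $r$ in $(\mathbb C^s)^{\otimes q}$ is given by $qrs$ parameters. The entries of its $t$-th tensor power have degree at most $t$ in each parameter, which gives the dimension bound.

By maximality of the volume, every $\phi^{\otimes t}$ with $\phi\in\mathcal F_s$ has coefficients of modulus at most one in the chosen basis. Hence $[\phi]^{\otimes t}\preceq\nu_t\sum_{\phi'\in\mathcal N_t}[\phi']^{\otimes t}$. Applying this to $U^{-1}\phi$ and averaging over $U$ gives $[\phi]^{\otimes t}\preceq M_t$. A tensor of rank at most $r$ is supported on subspaces $V_j$ of dimension at most $r$. So Lemma 8(a) extends the inequality to all dimensions, and it passes to limits.

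For (A.13), write $F=F_r(\rho)$, and let $\Psi$ be a purification of $\rho$ with one auxiliary mode. Let $P_j$ project onto the eigenvectors of the mode-$j$ marginal with eigenvalue above $1/s$. Its rank is at most $s$. Decompose $\Psi=\sum_{j=0}^q\Psi_j$, where

$$\Psi_0=P_1\cdots P_q\Psi,\qquad\Psi_j=P_1\cdots P_{j-1}(I-P_j)\Psi\quad(j\ge1).$$

Local projectors increase neither rank nor norm. By Lemma 8(a) and (3.2), for every $u\le t$,

$$\langle\Psi_0^{\otimes u},M_u\Psi_0^{\otimes u}\rangle\le\nu_t^2F^u, \tag{A.14}$$

where $M_0=1$.

For $j\ge1$, the mode-$j$ marginal $\sigma_j$ of $[\Psi_j]$ has trace at most one and norm at most $1/s$. Let $\Pi^{(j)}_u$ be the sum of the $\Pi_\lambda$ with at most $r$ rows, acting on $u$ copies of mode $j$. These partitions have $f^\lambda\le r^u$. Apply Cauchy's identity with $r$ variables equal to $s/2$, at which each such $s_\lambda$ is at least $(s/2)^u$. This gives

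$$\langle\Psi_j^{\otimes u},\Pi_u^{(j)}\Psi_j^{\otimes u}\rangle\le(2r/s)^u\det(I-s\sigma_j/2)^{-r}\le(2r/s)^ue^{rs}. \tag{A.15}$$

Expand $\Psi^{\otimes t}$ into products of the $\Psi_j$. Consider a product $\Xi$ in which $\Psi_j$ occurs $t_j$ times. On the corresponding groups of copies, form

$$X=M_{t_0}\otimes\Pi^{(1)}_{t_1}\otimes\cdots\otimes\Pi^{(q)}_{t_q}.$$

This is a positive element of $\mathcal A_t$. It dominates $[\phi]^{\otimes t}$ for $\phi\in\mathcal F_s$, because the marginals of $[\phi]$ have rank at most $r$. Lemma 8(b) gives $M_t\preceq\nu_t^2X$. By (A.14) and (A.15),

$$\|M_t^{1/2}\Xi\|\le B_t^{1/2}F^{t_0/2}(2r/s)^{(t-t_0)/2}.$$

Summing over all products by the triangle inequality proves (A.13). $\square$

**Lemma 10.** *Let $g=qr^2$. For $R\ge\eta$, any ball of radius $R$ in trace distance contains at most $(2gR/\eta)^{Cg}$ points of $\mathcal N_*$.*

***Proof of Lemma 10.*** Let $\phi_1,\dots,\phi_L$ be points of $\mathcal N_*$ in the ball, with $L\ge2$. Put $k=\lceil4(R/\eta)^2\log L\rceil$, and consider the matrix with entries

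$$\{1-\omega(\phi_i,\phi_j)/(4R^2)\}^k .$$

Its diagonal entries are one and its other entries lie in $[0,1/L]$, so it has rank $L$.

It is also a linear combination of the matrices $(|\langle\phi_i,\phi_j\rangle|^{2u})_{i,j}$ for $0\le u\le k$. By the dimension bound in Lemma 9 with $s=r$, each of these has rank at most $(k+1)^{2g}$. Hence $L\le(k+1)^{2g+1}$, that is,

$$\log L\le3g\log\{8(R/\eta)^2\log L\}.$$

This implies $\log L\le Cg\log(2gR/\eta)$. $\square$

### A.2 Proof of theorems

***Proof of Theorem 1.*** The claim is trivial if $\delta\ge1$. We take $C_0=306\,C_1$ and may then assume $17\delta_q<1$.

First consider $2q$ modes, merged along a uniform perfect matching $\mu$. Suppose $\mathrm{Res}_r(\psi)>0$, and let $T_0$ have rank at most $r$. Put $E=\psi-T_0$, and apply Lemma 7 with $\rho=[E]/\|E\|^2$.

In computing $\mathrm{Res}_r(\psi;\mu)$ it suffices to consider $T$ with $\|\psi-T\|\le\|E\|$. For these, $\|T-T_0\|\le2\|E\|$. If $\mu$ has the property in Lemma 7, then (A.10) gives

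$$\|\psi-\widetilde T\|^2=\|E\|^2-2\operatorname{Re}\langle E,\widetilde T-T_0\rangle+\|\widetilde T-T_0\|^2\le\|\psi-T\|^2+16\delta_q\|E\|^2 .$$

So $\mathrm{Res}_r(\psi;\mu)\ge\mathrm{Res}_r(\psi)-16\delta_q\|E\|^2$ with probability at least $1-\delta_q$. Take expectations and let $\|E\|^2$ tend to $\mathrm{Res}_r(\psi)$. We obtain

$$\mathbb E\,\mathrm{Res}_r(\psi;\mu)\ge(1-17\delta_q)\,\mathrm{Res}_r(\psi), \tag{A.16}$$

which also holds when $\mathrm{Res}_r(\psi)=0$.

For a state $\rho$, apply Lemma 7 with $T_0=0$ and with $T$ a unit vector. Then

$$\|\rho^{1/2}T\|\le\|\rho^{1/2}\widetilde T\|+\delta_q\le\sqrt{F_r(\rho)}+2\delta_q .$$

Thus $F_r(\rho;\mu)\le F_r(\rho)+4\delta_q$ with probability at least $1-\delta_q$, and

$$\mathbb E\,F_r(\rho;\mu)\le F_r(\rho)+5\delta_q. \tag{A.17}$$

Now let $n$ be arbitrary. A random $q$-colouring arises from a random $2q$-colouring by merging the colours along an independent uniform matching and labelling its edges. Apply (A.16) and (A.17) conditionally at each of the levels $q,2q,4q,\dots$. As $j\to\infty$, a random $2^jq$-colouring is injective with probability tending to one, and an injective colouring changes neither $\mathrm{Res}_r$ nor $F_r$. Since $\sum_{j\ge0}\delta_{2^jq}\le18\delta_q$, both bounds follow. $\square$

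***Proof of Theorem 2.*** The difference $F_r(\rho;\kappa)-F_r(\rho)$ is nonnegative, and by Theorem 1 its mean is at most $\varepsilon/20$. It is therefore at most $\varepsilon/2$ with probability at least $9/10$. Fix $\kappa$, write $F=F_r(\rho;\kappa)$, and let $y$ be the outcome of measuring $Y$.

By (A.13), $\mathbb Ey\le B_t(\sqrt F+\beta)^{2t}$. By Markov's inequality and the choice of $t$, with probability at least $1-1/400$,

$$y^{1/t}\le e^\beta(\sqrt F+\beta)^2\le F+6\beta .$$

For the lower bound we may assume $F>2\beta$. Let $\phi$ attain $F$ in the closure of the unit vectors of reshaped rank at most $r$. Let $N_\phi$ be the sum of the projectors $[\phi]$ over the $m$ copies. Lemma 9 gives

$$Y\succeq\binom{N_\phi}t\Big/\binom mt\succeq y_0P,\qquad y_0=(F-2\beta)^t,\quad P=\mathbb 1\{N_\phi\ge m(F-\beta)\},$$

where we used $t\le\beta m$.

In $\rho^{\otimes m}$, the count $N_\phi$ is binomial with mean $mF$. Since $m\ge100/\beta^2$, Chebyshev's inequality gives $\operatorname{tr}\{(I-P)\rho^{\otimes m}\}\le1/400$.

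Put $Q=\mathbb 1\{Y<y_0/400\}$. Then $y_0\|QPQ\|\le\|QYQ\|\le y_0/400$, so $\|QP\|\le1/20$. For a purification $\Psi$ of $\rho^{\otimes m}$,

$$\|Q\Psi\|\le\|QP\|+\|(I-P)\Psi\|\le1/10 .$$

So with probability at least $99/100$ we have $y^{1/t}\ge400^{-1/t}(F-2\beta)\ge F-3\beta$.

As $6\beta=\varepsilon/2$, the three events together give $|\widehat F-F_r(\rho)|\le\varepsilon$, with probability above $4/5$. Finally, (R1) gives $m=O\{q^3r^2\varepsilon^{-4}\log(2r/\varepsilon)\}$ and $q=O(r^{60}\varepsilon^{-12})$. $\square$

***Proof of Theorem 3.*** Write $M=M_{\mathcal N_*}$ and $Q=\mathbb 1\{M<1/100\}$.

Under $\mathsf H_0$, every reshaped marginal has rank at most $r$, so step 2 never rejects. By Lemma 8(a) we may take $\psi\in\mathcal F_r$. For each $U$, some point of $\mathcal N_*$ is within distance $\eta$ of $U^{-1}\psi$. Retaining only that term of (3.2) shows that $M\succeq\sigma$ for a state $\sigma$ with

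$$\langle\psi^{\otimes t},\sigma\psi^{\otimes t}\rangle\ge(1-\eta^2)^t\ge0.999 .$$

A top unit eigenvector $v$ of $\sigma$ then satisfies $M\succeq0.999[v]$ and $|\langle v,\psi^{\otimes t}\rangle|^2\ge0.998$. Hence $\|Qv\|^2\le0.01/0.999$, and

$$\|Q\psi^{\otimes t}\|\le\|Qv\|+\sqrt{0.002}<0.15 .$$

The test rejects with probability below $1/10$.

Under $\mathsf H_1$, Theorem 1 and Markov's inequality give $\mathrm{Res}_r(\psi;\kappa)\ge\varepsilon^2/2$ with probability at least $19/20$. Fix such a colouring. If some marginal has weight at least $\tau$ outside its $r$ largest eigenvalues, step 2 is passed with probability at most $1/27$.

Otherwise, let $P_j$ project onto $r$ leading eigenvectors of the $j$-th marginal, or onto the whole mode if its dimension is smaller. Put $\chi=P_1\cdots P_q\psi$. Then $\langle\psi,\chi\rangle=\|\chi\|^2\ge1-q\tau$, and so

$$\|\psi^{\otimes t}-\chi^{\otimes t}\|^2=1-\|\chi\|^{2t}\le tq\tau=1/100 .$$

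Embed $\chi$ in $(\mathbb C^r)^{\otimes q}$. Every $\phi\in\mathcal F_r$ has $|\langle\phi,\chi\rangle|^2\le1-\varepsilon^2/2$.

For fixed $U$, group the points $\phi\in\mathcal N_*$ according to the integer $j\ge0$ with

$$2^{j-1}\varepsilon^2\le1-|\langle U\phi,\chi\rangle|^2<2^j\varepsilon^2 .$$

The $j$-th group lies in a ball of radius $2^{j/2}\varepsilon$. With $x=t\varepsilon^2$, Lemmas 8(a) and 10 give

$$\langle\chi^{\otimes t},M\chi^{\otimes t}\rangle\le\sum_{j\ge0}(4000\,g^22^jx)^{Cg}\exp(-2^{j-1}x)\le10^{-5},$$

because $x\ge C_2g\log(2g)$ and $C_2$ is large. Thus $\|(I-Q)\chi^{\otimes t}\|^2\le10^{-3}$, and step 3 accepts with probability at most $(10^{-3/2}+1/10)^2<1/27$.

The overall acceptance probability under $\mathsf H_1$ is at most $1/20+1/27<1/10$. The algorithm uses

$$O(qr^2/\tau)+t=O\{q^3r^4\log(2qr)/\varepsilon^2\}$$

copies, with $q=O(r^{60})$. $\square$
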